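\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\a}{\mathbf{a}}
\newcommand{\ep}{\varepsilon}
\newcommand{\W}{\mathcal{W}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\indc}{\mathbf{1}}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\var}{Var}
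\DeclareMathOperator{\cum}{Cum}
\DeclareMathOperator*{\osc}{osc}

\title{Smoothness of the surface tension for degenerate convex $\nabla\phi$-interface models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the surface tension of the $\nabla\phi$ interface model is an infinitely differentiable function of the tilt and of the temperature. This holds in every dimension $d\geq 2$ and for every convex potential whose curvature grows or decays like $|x|^{r-2}$ for some $r>1$. These models therefore have no phase transition of any finite order. The potential need not be differentiable, and it may be affine on long intervals. Outside perturbative regimes, the highest regularity previously available was $C^{2,\alpha}$ in the tilt, proved by Armstrong and Wu (2022) for uniformly convex potentials with a H\"older continuous second derivative.

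The proof adds white noise to the interface, which makes its Hamiltonian smooth. We then differentiate the Langevin dynamic of the new field with respect to the parameters. Interpolation in the parameter converts an upper bound on the fluctuations of the height into a bound on its derivative, and a De Giorgi estimate makes this bound self-improving.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the regularity of the free energy of the $\nabla\phi$ (or Ginzburg--Landau) model, the standard effective description of an interface between two phases. Let $d\geq2$, let $\T_L:=(\Z/L\Z)^d$, and let $E_L$ be the set of edges $e=(x,x+e_i)$ of $\T_L$. For such an edge, a function $\phi:\T_L\to\R$ and a vector $u\in\R^d$, set $\nabla\phi(e):=\phi(x+e_i)-\phi(x)$ and $u(e):=u_i$. The random surface with potential $V$ and tilt $u$ is the probability measure
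\begin{equation}\label{model}
\frac{1}{Z_L(V,u)}\exp\Big(-\sum_{e\in E_L}V\big(u(e)+\nabla\phi(e)\big)\Big)\prod_{x\neq0}d\phi(x),\qquad \phi(0)=0,
\end{equation}
where $Z_L(V,u)$ is the normalizing constant. Its \emph{surface tension} at inverse temperature $\beta>0$ is
\begin{equation}\label{sigma}
\sigma(\beta,u):=-\lim_{L\to\infty}L^{-d}\log Z_L(\beta V,u).
\end{equation}
This function governs the macroscopic behavior of the interface. It is the Lagrangian of the variational problem for the limit shape \cite{DGI}, its gradient is the flux in the hydrodynamic equation \cite{FS}, and its Hessian determines the covariance of the limiting Gaussian free field \cite{NS,GOS,AW}.

A singularity of $\sigma$ is a phase transition, and none is expected when $V$ is convex. The usual proofs of smoothness of a free energy require summable correlations. They do not apply here, since the field is massless and the correlations of its gradient decay like $|x|^{-d}$. The known results include the following.
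\begin{itemize}
\item If $0<c\leq V''\leq C$, then $\sigma$ is $C^{1,1}$ in $u$ (Funaki and Spohn \cite{FS}) and uniformly convex \cite{DGI,GOS}. Whether it is $C^2$ remained open for more than twenty years (see \cite{F}).
\item Armstrong and Wu \cite{AW} settled this question. They proved that $\sigma$ is $C^{2,\alpha}$ in $u$ when $V''$ is also H\"older continuous. Armstrong and Dario \cite{AD} obtained $C^2$ regularity by a dynamical method.
\item For degenerate convex potentials of superquadratic growth, Dario established the sharp upper bounds on the variance of the height \cite{D1}, and later the hydrodynamic limit \cite{D2}.
\item Higher derivatives have been controlled for small perturbations of the Gaussian model, by renormalization group methods \cite{BY,AKM,ABKM}.
\end{itemize}
We work with the following class of potentials. Below, $V'$ denotes the right derivative.

\begin{assumption}\label{ass}
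The function $V:\R\to\R$ is convex, and there is an exponent $r>1$ such that
\[
0<\liminf_{|x|\to\infty}\frac{V'(x+1)-V'(x)}{|x|^{r-2}}\leq\limsup_{|x|\to\infty}\frac{V'(x+1)-V'(x)}{|x|^{r-2}}<\infty .
\]
\end{assumption}

\begin{theorem}[Smoothness of the surface tension]\label{main}
Let $d\geq2$ and let $V$ satisfy Assumption~\ref{ass}. Then the limit \eqref{sigma} exists and
\[
\sigma\in C^\infty\big((0,\infty)\times\R^d\big).
\]
\end{theorem}

\begin{remark}
Assumption~\ref{ass} covers the potentials with $0<c\leq V''\leq C$, all the degenerate potentials of \cite{D1}, and $|x|^r$ for every $r>1$. It requires no symmetry and no smoothness. For instance, it holds for $|x|+x^2$, for $(|x|-1)_+^4$, and for the piecewise linear interpolation of $x^2$ between the integers. To our knowledge, the existence of a third derivative of $\sigma$ is new even when $V$ is smooth and uniformly convex.
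\end{remark}

\begin{remark}
Convexity is what rules out phase transitions. Biskup and Koteck\'y \cite{BK} found a smooth family of nonconvex potentials of quadratic growth along which a first-order transition occurs.
\end{remark}

\subsection{Outline of the proof}

\subsubsection{Reduction to a finite-volume estimate}
We replace $\beta V$ by a regularized potential $U$ depending on $L$. The free energy $\sigma_L$ of $U$ on $\T_L$ is within $C\log L/L$ of $\sigma$. By interpolation, it then suffices to bound each derivative of $\sigma_L$ by $L^{o(1)}$. Losses of size $L^{o(1)}$ are thus harmless, and we use this throughout.

\subsubsection{Smoothing the Hamiltonian}
Let $\psi$ be the sum of $\phi$ and independent standard Gaussian variables. The field $\psi$ has the same free energy as $\phi$, up to a constant. The derivatives of its Hamiltonian are cumulants of the law of $\phi$ given $\psi$. This law is massive, so they are bounded and essentially local even when $V$ is not smooth. The Hessian of the new Hamiltonian is the Laplacian of a network with conductances $\a(x,y)=\cov(\phi(x),\phi(y)\mid\psi)$. We show that these conductances are elliptic up to a factor $L^{o(1)}$ pointwise, and up to a constant on average. In particular $|\psi|\leq L^{o(1)}$ with high probability.

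\subsubsection{A self-improving bound}
Let $(\beta,u)$ move along a segment parametrized by $s$. Let $\psi_s$ be the stationary Langevin dynamic of the smoothed field, driven by the same noise for all $s$. Suppose that $|\nabla\partial_s\psi|\leq M$. We argue in three steps, omitting factors $L^{o(1)}$.
\begin{enumerate}
\item[(i)] Energy estimates and the Gagliardo--Nirenberg inequality \emph{in the variable $s$} bound $\nabla\partial_s^n\psi$ by $M^n$ in mean square, for every $n$.
\item[(ii)] Hence $s\mapsto\psi_s(x)$ varies on the scale $1/M$. Its size is at most $1$, so $|\partial_s\psi|\leq M$. The bound we assumed on the gradient thus holds for the function itself.
\item[(iii)] The function $\partial_s\psi$ solves a linear parabolic equation with coefficients $\a$. A H\"older estimate at scale $\rho$ gives $|\nabla\partial_s\psi|\leq\rho^{-\alpha}M+\rho^2$, which is smaller than $M$ for a suitable $\rho$.
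\end{enumerate}
Iterating gives $M=L^{o(1)}$, and (i) then controls every derivative of $\sigma_L$. We never need to homogenize the linearized equation.

\subsection{Discussion and background}

The study of the model goes back to Brascamp, Lieb and Lebowitz \cite{BLL}; see \cite{F} for a survey. Beyond uniform convexity, upper bounds on the fluctuations were obtained by Magazinov and Peled \cite{MP}, Dario \cite{D1} and Sellke \cite{S}. Buchholz, Cotar and Schweiger \cite{BCS} recently identified the scaling limit at zero tilt for a class of nonconvex potentials. Step (ii) above shows that a fluctuation bound of the type proved in \cite{D1} carries information on derivatives of all orders, provided that it holds at every tilt.

The result closest to Theorem~\ref{main} in homogenization theory is due to Armstrong, Ferguson and Kuusi \cite{AFK}. They proved higher regularity of the effective Lagrangian for smooth, uniformly convex Lagrangians with a finite range of dependence, by homogenizing the linearized equations of all orders.

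Several of our tools are borrowed. Differentiating the Langevin dynamic in the tilt is the point of view of \cite{AD}, which builds on the coupling of \cite{FS}. Improving a Hamiltonian by integrating out some variables goes back to \cite{BLL} (see also \cite{CD}), and Gaussian convolution is used for this purpose in \cite{BB}. The estimates in step (i) are of the kind introduced by Moser \cite{M66}. Closing a corrector estimate with a small gain from regularity theory is a feature of the work of Gloria and Otto \cite{GO}. The H\"older estimate follows De Giorgi \cite{DG} and Moser \cite{M64}; for lattice equations with averaged ellipticity, see \cite{MO,ACS}. The new ingredient is the loop (i)--(iii).

\subsection{Further comments and perspective}

We do not prove that $\sigma$ is real analytic, although we expect it to be. Assumption~\ref{ass} also excludes potentials of linear growth, such as $|x|$, and hard-core potentials. For those, the conductances of the smoothed field are more degenerate than Proposition~\ref{ellip} allows. The moderated environments of \cite{MO,D1} may be useful there.

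\subsection{Organization of the paper}

Section~\ref{s2} lists the standard results that we use. Section~\ref{s3} approximates $\sigma$ in finite volume. Section~\ref{s4} studies the smoothed Hamiltonian, and Section~\ref{s5} proves the H\"older estimate. Section~\ref{s6} carries out steps (i)--(iii) and proves Theorem~\ref{main}.

\subsection{Convention for constants and exponents}

We fix a compact rectangle $\K\subset(0,\infty)\times\R^d$ with nonempty interior. We always take $(\beta,u)\in\K$ and $L$ large. Unless stated otherwise, the constants $c,C$ and the terms $o(1)$ depend only on $d$, $V$, $\K$, and the orders of the derivatives or moments involved. A quantity is \emph{negligible} if it is $O(L^{-K})$ for every $K$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability.

\section{Notation and preliminary results}\label{s2}

\subsection{General notation}

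We write $|x-y|$ for the $\ell^\infty$ distance on $\T_L$, and $x\sim y$ when $x$ and $y$ share an edge. Distances to an edge are measured from its first endpoint. We set $\Lambda_\rho:=\{x:|x|\leq\rho\}$ and $Q_\rho:=(-\rho^2,0]\times\Lambda_\rho$, and $\fint$ denotes an average. A \emph{form} is a function on $E_L$. It is \emph{closed} if it equals $v+\nabla f$ for some $v\in\R^d$ and $f:\T_L\to\R$. The Euclidean norm of a function or a form is $\|\cdot\|$, and $\nabla\cdot$ is minus the adjoint of $\nabla$.

\subsection{Log-concave measures and interpolation}

Marginals of log-concave densities are log-concave \cite{P}. If a probability measure $e^{-\Phi}dz$ on a Euclidean space satisfies $D^2\Phi\geq\lambda>0$, and if $Y$ is $K$-Lipschitz, then \cite{L}
\begin{equation}\label{conc}
\P\big[|Y-\E Y|\geq s\big]\leq2\exp\big(-\lambda s^2/2K^2\big).
\end{equation}
By H\"older's inequality, joint cumulants of order $k\geq2$ satisfy
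\begin{equation}\label{cumb}
|\cum(F_1,\dots,F_k)|\leq C\prod_{i}\|F_i-\E F_i\|_{L^k}.
\end{equation}
We use two cases of the Gagliardo--Nirenberg inequality \cite{N} on $I:=[0,1]$. For smooth $f$ and $1\leq j\leq m$,
\begin{align}
\|f^{(j)}\|_{L^{2m/j}(I)}&\leq C\|f\|_\infty^{1-j/m}\big(\|f^{(m)}\|_{L^2(I)}+\|f\|_\infty\big)^{j/m},\label{GN}\\
\|f^{(j)}\|_{\infty}&\leq C\|f\|_\infty^{1-j/m}\big(\|f^{(m+1)}\|_{L^2(I)}+\|f\|_\infty\big)^{j/m}.\label{LK}
\end{align}

\subsection{The Helffer--Sj\"ostrand representation}

Let $U$ be smooth and convex with $U''$ bounded, and let $\zeta$ be a form. For $z\in\R^{\T_L}$ put
\begin{equation}\label{Phi}
\eta:=\zeta+\nabla z,\qquad\Phi(z):=\sum_{e}U(\eta(e))+\tfrac12\|z\|^2.
\end{equation}
We denote by $\langle\cdot\rangle$, $\cov$ and $\cum$ the expectation, covariance and cumulants under the probability measure proportional to $e^{-\Phi(z)}dz$.

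\begin{proposition}[\cite{HS,NS,DGI}]\label{HSprop}
There is a random triple $(z,z',p)$, with expectation $\mathbf E$, such that $z$ and $z'$ both have law $\langle\cdot\rangle$, the matrix $p$ is doubly stochastic, and
\begin{equation}\label{HS}
\cov(F,G)=\mathbf E\sum_{x,y}\partial_xF(z)\,p(x,y)\,\partial_yG(z')
\end{equation}
for all locally Lipschitz $F,G$ with polynomially bounded gradients.
\end{proposition}

Here $z$ and $z'$ are the values of the stationary Langevin dynamic at time $0$ and at an independent exponential time of mean one. The matrix $p$ is the transition matrix, between these two times, of the walk with conductances $U''(\eta)$.

The density $e^{-\Phi}$ is log-supermodular. Consequently, nondecreasing functions are positively correlated, and their conditional expectations given some of the coordinates are nondecreasing \cite{KR}. We refer to these two facts as the FKG property.

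\section{Finite-volume approximation of the surface tension}\label{s3}

\subsection{A regularized potential}

Set
\[
h:=(\log L)^{1/(r-1)},\qquad[x]:=1+\min(|x|,h).
\]
Consider the function which equals $V$ on $[-h,h]$ and is continued affinely with slopes $V'(\pm h)$, and the function $\frac12h^{r-2}(|x|-h)_+^2$. Let $V_1$ and $V_2$ be their convolutions with a nonnegative mollifier at scale $1/L$. From now on,
\[
U:=\beta V_1+V_2,\qquad\sigma_L(\beta,u):=-L^{-d}\log Z_L(U,u).
\]
The function $U$ is smooth and convex. Assumption~\ref{ass} gives $xV'(x)\asymp V(x)\asymp|x|^r$ for large $|x|$. It follows that there is a constant $R\geq1$ such that
\begin{gather}
c[x]^{r-2}\leq U'(x+R)-U'(x)\leq C[x]^{r-2},\label{U1}\\
c|x|[x]^{r-1}-C\leq U(x),\ \beta V(x)\leq C(1+|x|)^{r+2},\label{U2}\\
|U(x)-\beta V(x)|\leq C(1+|x|)^r/L\quad\text{for }|x|\leq h-1,\label{U3}\\
|V_1'|\leq C\log L,\qquad|V_1^{(k)}|+|V_2^{(k)}|\leq CL^k\quad\text{for }k\geq2.\label{U4}
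\end{gather}

\subsection{Stochastic integrability of the gradient}

The next statement is a variant of \cite[Proposition 3.1]{D1} for tilted surfaces.

\begin{proposition}\label{tails}
Let $\widetilde U$ be either $U$ or $\beta V$. Sample $\phi$ from \eqref{model} with potential $\widetilde U$, and let $\eta:=u+\nabla\phi$. Then, for every edge $e$ and every $s\geq0$,
\[
\P\big[|\eta(e)|\geq s\big]\leq C\exp\big(-cs[s]^{r-1}\big).
\]
\end{proposition}

\begin{proof}
Integration by parts gives $\E\sum_e\widetilde U'(\eta(e))\nabla\phi(e)=L^d-1$. By convexity,
\[
\E\sum_e\widetilde U(\eta(e))\leq\sum_e\widetilde U(u(e))+L^d.
\]
Translation invariance and \eqref{U2} then yield $\E|\eta(e)|\leq C_1$ for some constant $C_1$.

By Pr\'ekopa's theorem, the density of $\eta(e)$ is $ge^{-\widetilde U}$ with $g$ log-concave. The interval $[-2C_1,2C_1]$ has probability at least $1/2$, so it contains a point where $g\geq c$. The interval $[2C_1+1,2C_1+2]$ has probability at most $1$, so it contains a point where $g\leq C$. Concavity of $\log g$ gives $g(x)\leq Ce^{Cx}$ for $x\geq2C_1+2$. The same argument applies on the negative half-line, and we conclude with \eqref{U2}.
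\end{proof}

\subsection{Rate of convergence}

\begin{proposition}\label{rate}
The limit \eqref{sigma} exists, and $|\sigma_L-\sigma|\leq C\log L/L$ on $\K$.
\end{proposition}

\begin{proof}
Write $Z_L:=Z_L(\beta V,u)$ and $\tau_L:=-L^{-d}\log Z_L$. Jensen's inequality, used in both directions, bounds $|\sigma_L-\tau_L|$ by $d\max\E|(U-\beta V)(\eta(e))|$, the maximum being over the edges and the two measures of Proposition~\ref{tails}. That proposition, \eqref{U2} and \eqref{U3} bound this quantity by $C/L$, because $h^r/\log L\to\infty$.

Next let $N=mL$ with $m\geq1$ an integer, and sample $\phi$ on $\T_N$ with potential $\beta V$. Let $\Gamma$ be the set of nonzero vertices having a coordinate divisible by $L$, and let $n:=|\Gamma|\leq dN^d/L$. Let $f$ be the density of $\phi|_\Gamma$. Pinning $\phi$ to zero on $\Gamma$ splits the torus into $m^d$ identical cells. Hence $f(0)=Y_L^{m^d}/Z_N$, where $Y_L$ does not depend on $m$.

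The density $f$ is log-concave. It is also centered, since $\E\nabla\phi=0$ by translation invariance. Its entropy $\mathsf S:=-\int f\log f$ therefore satisfies
\[
-\mathsf S\leq\log f(0)\leq n-\mathsf S .
\]
The first inequality is Jensen's. The second follows by integrating $\log f(0)\leq\log f(y)-y\cdot D\log f(y)$ against $f$.

By Proposition~\ref{tails}, $\var\phi(x)\leq CN^2$, and so $\mathsf S\leq Cn\log N$. The function $-\partial_x\log f$ is the conditional expectation of $\partial_x\sum_e\beta V(\eta(e))$ given $\phi|_\Gamma$. The Fisher information $\mathsf I$ of $f$ is thus at most $Cn$. Stam's inequality $\mathsf S\geq\frac n2\log(2\pi e\,n/\mathsf I)$ (see \cite{DCT}) gives $\mathsf S\geq-Cn$. Altogether,
\[
|\log Z_N-m^d\log Y_L|\leq CN^d\log N/L.
\]
Comparing with the case $m=1$ gives $|\tau_{mL}-\tau_L|\leq C\log(mL)/L$. So $\tau_{2^kL}$ converges as $k\to\infty$, and its limit is within $C\log L/L$ of $\tau_L$. Comparing $\tau_{2^kL}$ and $\tau_{2^kL'}$ with $\tau_{2^kLL'}$ shows that this limit does not depend on $L$.
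\end{proof}

\section{The smoothed Hamiltonian}\label{s4}

\subsection{Definition}

With the notation \eqref{Phi}, define for every form $\zeta$
\[
\W(\zeta):=-\log\int e^{-\Phi(z)}dz,\qquad J(e):=\frac{\partial\W}{\partial\zeta(e)}=\langle U'(\eta(e))\rangle,\qquad\a(x,y):=\cov(z(x),z(y)).
\]
These quantities also depend on $\beta$. By \eqref{HS}, $\a=\mathbf Ep$ is a symmetric stochastic matrix.

The change of variables $z\mapsto z-g$ gives the following rule:
\begin{equation}\label{tilt}
\text{replacing $\zeta$ by $\zeta+\nabla g$ changes the law of $\eta$ as does the weight $e^{g\cdot z}$.}
\end{equation}
It also gives $\W(\zeta+\nabla g)=\W(\zeta)+\frac12\|g\|^2-\log\langle e^{g\cdot z}\rangle$. Writing $D$ for the differential in $\zeta$, we obtain
\begin{equation}\label{hess}
D^2\W[\nabla g,\nabla g]=\frac12\sum_{x,y}\a(x,y)(g(x)-g(y))^2,\qquad\nabla\cdot DJ[\nabla g](x)=\sum_y\a(x,y)(g(y)-g(x)).
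\end{equation}

Let $\nu_{\beta,u}$ be the probability measure proportional to $e^{-\W(u+\nabla\psi)}d\psi$ on the functions $\psi$ of zero mean. Substituting $\phi=\psi+z$, modulo constants, we find that
\begin{equation}\label{same}
\sigma_L(\beta,u)=-L^{-d}\log\int e^{-\W(u+\nabla\psi)}d\psi+\text{a constant depending only on $d$ and $L$}.
\end{equation}
The same substitution shows the following. If $\psi$ has law $\nu_{\beta,u}$ and $z$ is then sampled from $\langle\cdot\rangle$ with $\zeta=u+\nabla\psi$, then $\eta$ has the law considered in Proposition~\ref{tails}, with $\widetilde U=U$.

\subsection{Ellipticity and range of the conductances}

Fix $\gamma$ with $(r-2)_+<\gamma<r-1$, and set
\[
\Psi_x:=\exp\big(\max_e\,[\eta(e)]^\gamma\big),
\]
where $e$ ranges over the edges having an endpoint within distance $1$ of $x$. Since $h^\gamma=o(\log L)$, both $\Psi_x$ and its Lipschitz constant as a function of $\eta$ are at most $L^{o(1)}$. We measure the local degeneracy of $\a$ by
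\begin{equation}\label{omega}
\omega(x):=\sum_y\a(x,y)|x-y|^2+\max_{y\sim x}\a(x,y)^{-1}.
\end{equation}

\begin{proposition}\label{ellip}
There is a length $\ell_0=(\log L)^C$ such that, with $\ell:=\ell_0(\log L)^2$, the following hold for every form $\zeta$.
\begin{enumerate}
\item[(i)] $\sum_y\a(x,y)e^{|x-y|/\ell_0}\leq2$ for every $x$.
\item[(ii)] $\a(x,y)\geq a_*$ whenever $x\sim y$, where $a_*=L^{-o(1)}$.
\item[(iii)] $\sum_{x\in\Lambda_\rho}\omega(x)^{d+2}\leq C\sum_{x\in\Lambda_{3\rho}}\langle\Psi_x\rangle$ for $\ell\leq\rho\leq L/10$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the conditional law of one or two heights.} Let $X=\{x\}$, or $X=\{x,y\}$ with $y\sim x$. Condition on $z$ outside $X$. We write $\langle\cdot\rangle_X$ for the conditional expectation, $\pi$ for the conditional density, and $z^*$ for its mode. Let $g$ be the maximum of $[\eta(e)]$ over the edges touching $X$, evaluated at $z^*$, and let $m:=g^{(r-2)_+}$.

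By \eqref{U1}, moving $z|_X$ from $z^*$ to $z^*+b$ changes each $U'(\eta(e))$ by at most $Cm(1+|b|)^r$. The gradient of $-\log\pi$ vanishes at $z^*$, and its Hessian is at least the identity. Therefore
\begin{equation}\label{pi}
e^{-Cm|b|(1+|b|)^r}\leq\frac{\pi(z^*+b)}{\pi(z^*)}\leq e^{-|b|^2/2},\qquad\text{and so}\qquad c\leq\pi(z^*)\leq Cm^{|X|}.
\end{equation}
Integration by parts gives $\langle\|z|_X-z^*\|^2\rangle_X\leq2$. With conditional probability at least $1/2$ we thus have $\Psi_x\geq\exp((g-4)_+^\gamma)$. As $\gamma>(r-2)_+$, for every $k$,
\begin{equation}\label{gm}
(ge^m)^k\leq C_k\langle\Psi_x\rangle_X.
\end{equation}

\emph{Step 2: the lower bound.} Take $X=\{x,y\}$, where $e=(x,y)$ is an edge. Using two independent samples, the conditional covariance of $z(x)$ and $z(y)$ equals
\[
\int_{a>a',\,b>b'}(a-a')(b-b')\,\pi(a,b)\pi(a',b')\,(1-e^{-\Delta}),\qquad\Delta:=\int_{a'}^a\!\int_{b'}^bU''(\zeta(e)+t-s)\,dt\,ds\geq0.
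\]
Write $z^*=(a^*,b^*)$. Restrict the integral to the set where $a-a^*\in[1,2]$, $b-b^*\in[R,R+1]$, and $a'-a^*,\,b'-b^*\in[-1,0]$. There $\Delta\geq c/g$, by \eqref{U1} and because $r>1$. By \eqref{pi}, the conditional covariance is at least $cg^{-1}e^{-Cm}$.

By the FKG property, $\langle z(x)\rangle_X$ and $\langle z(y)\rangle_X$ are positively correlated. So $\a(x,y)$ is at least the mean of the conditional covariance. Jensen's inequality and \eqref{gm} give
\begin{equation}\label{low}
\a(x,y)^{-(d+2)}\leq C\langle\Psi_x\rangle,
\end{equation}
and the same bound holds with $\Psi_y$. This proves (ii).

\emph{Step 3: the upper bound.} Fix a vertex $x$ and an edge $e$. Let $w\neq x$ be an endpoint of $e$, take $X=\{w\}$, and write $m_w$ for the corresponding value of $m$. The function $\bar J:=\langle U'(\eta(e))\rangle_X$ depends only on the values of $z$ at the neighbors of $w$. By \eqref{U1} and \eqref{pi}, each of its partial derivatives is bounded in absolute value by
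\[
\langle U''(\eta(e))\rangle_X+\max_{e'\ni w}\var_X\big(U'(\eta(e'))\big)\leq Cm_w^3.
\]
Put $\lambda_y:=\max_{w\sim y}m_w^3$, so that $1\leq\lambda_y\leq(\log L)^C$. Since $w\neq x$, formula \eqref{HS} gives
\[
\big|\cov\big(z(x),U'(\eta(e))\big)\big|=|\cov(z(x),\bar J)|\leq C\sum_{y\sim w}\mathbf E\big[p(x,y)\lambda_y(z')\big].
\]
For any $\chi:\T_L\to\R$, integration by parts shows that $\cov(z(x),\sum_y\chi(y)\partial_y\Phi)=\chi(x)$. Moreover $\sum_y\chi(y)\partial_y\Phi=\chi\cdot z+\sum_e\nabla\chi(e)U'(\eta(e))$. Hence
\begin{equation}\label{balance}
\sum_y\a(x,y)\chi(y)\leq\chi(x)+C\sum_y\mathbf E\big[p(x,y)\lambda_y(z')\big]\max_{|e-y|\leq2}|\nabla\chi(e)|.
\end{equation}
Take $\chi(y)=e^{|x-y|/\ell_0}$ with $\ell_0$ a large power of $\log L$. The last sum in \eqref{balance} is then at most half of the left side, which proves (i).

Now take $\chi(y)=(1+|x-y|)^k$ with $k=2(d+2)$. Young's inequality in \eqref{balance} gives
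\[
\sum_y\a(x,y)|x-y|^k\leq C\sum_y\mathbf E\big[p(x,y)\lambda_y(z')^k\big].
\]
Sum this over $x\in\Lambda_\rho$. The terms with $y\notin\Lambda_{2\rho}$ are negligible by (i). For the others, use $\sum_xp(x,y)=1$ and the bound $\langle\lambda_y^k\rangle\leq C\sum_{w\sim y}\langle\Psi_w\rangle$, which follows from \eqref{gm}. Together with Jensen's inequality and \eqref{low}, this proves (iii).
\end{proof}

\subsection{Derivatives along closed forms}

The partial derivatives of $J$ reflect the lack of smoothness of $V$ and can be as large as a power of $L$. Its derivatives along closed forms are much smaller. Let $F$ be either $U'$ or $V_1$, and let $\F=\F(\beta,\zeta)$ be the form $e\mapsto\langle F(\eta(e))\rangle$. In the first case, $\F=J$. For a form $\theta$, put
\[
\A\theta(e):=\sum_{|e'-e|\leq3\ell}|\theta(e')|+L^{-d}\sum_{e'}|\theta(e')|.
\]
The map $\A$ increases each $\ell^p$ norm, $1\leq p\leq\infty$, by a factor at most $(\log L)^C$.

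\begin{proposition}\label{der}
Let $j+k\geq1$. The partial derivatives of $\F$ of order $j$ in $\beta$ and $k$ in $\zeta$ are bounded by $L^C$. If $\theta_1,\dots,\theta_k$ are closed forms, then for every $\zeta$ and $e$,
\[
\big|\partial_\beta^jD^k\F[\theta_1,\dots,\theta_k](e)\big|\leq(\log L)^C\prod_{i=1}^k\A\theta_i(e).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: decay of cumulants.} Let $F_1,\dots,F_n$, with $n\geq2$, be $L^C$-Lipschitz functions of $z$, each depending on a single vertex or a single edge. If the union of their supports has diameter $\delta$, then
\begin{equation}\label{cluster}
|\cum(F_1,\dots,F_n)|\leq L^{C}e^{-\delta/(C\ell_0)}.
\end{equation}
To see this, center the $F_i$, so that each of their moments is at most $L^C$ by \eqref{conc}. Split them into two groups whose supports are at distance at least $\delta/n-2$. The cumulant would vanish if the two groups were independent. It is therefore a sum of products of moments in which one factor is a covariance $\cov(G,G')$, where $G$ and $G'$ are products of variables from the first and second group. By \eqref{HS}, H\"older's inequality and $p\leq1$,
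\[
|\cov(G,G')|\leq\sum_{x,y}\|\partial_xG\|_{L^4}\|\partial_yG'\|_{L^4}\,\a(x,y)^{1/2}.
\]
Proposition~\ref{ellip}(i) now gives \eqref{cluster}.

\emph{Step 2: partial derivatives.} Differentiate $\F(e)$ $j$ times in $\beta$ and once in each of $\zeta(e_1),\dots,\zeta(e_k)$. The result is a sum of at most $L^C$ cumulants of single-edge observables. These observables are $V_1$ or derivatives of $U$ and $V_1$, and in each cumulant their edges include $e,e_1,\dots,e_k$. A cumulant of order one appears only when all the derivatives fall on $F(\eta(e))$, and it is then at most $L^C$ by \eqref{U4}. So \eqref{cluster} bounds the derivative by
\begin{equation}\label{kernel}
L^C\exp\big(-\max_i|e_i-e|/(C\ell_0)\big).
\end{equation}
This proves the first assertion.

\emph{Step 3: closed forms.} On the box of radius $2\ell$ around $e$, the closed form $\theta_i$ has a primitive $g_i$ which vanishes at an endpoint of $e$. Extend $g_i$ by zero. Then $|g_i|\leq\A\theta_i(e)$, and $\theta_i-\nabla g_i$ vanishes within distance $\ell$ of $e$. Also $\|\theta_i\|_\infty\leq L^d\A\theta_i(e)$. By \eqref{kernel}, replacing each $\theta_i$ by $\nabla g_i$ causes an error which is a negligible multiple of $\prod_i\A\theta_i(e)$.

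By \eqref{tilt},
\[
D^k\F[\nabla g_1,\dots,\nabla g_k](e)=\cum\big(F(\eta(e)),\,g_1\cdot z,\dots,g_k\cdot z\big).
\]
Each derivative in $\beta$ either replaces $F$ by $\partial_\beta F\in\{V_1',0\}$, or inserts the additional argument $-\sum_{e'}V_1(\eta(e'))$. By \eqref{cluster}, we may restrict this sum to $|e'-e|\leq\ell$, with an error of the same kind as before. The restricted sum is $(\log L)^C$-Lipschitz in $z$. The function $g_i\cdot z$ has Lipschitz constant at most $(\log L)^C\A\theta_i(e)$. Finally, by \eqref{U1} and \eqref{U4},
\[
|V_1'|\leq C\log L,\qquad|F(a)-F(b)|\leq(\log L)^C(1+|a-b|).
\]
We conclude by \eqref{conc} and \eqref{cumb}.
\end{proof}

\subsection{Fluctuation estimates for the smoothed field}

\begin{proposition}\label{fluct}
There is a constant $C_0$ with the following property. Let $\psi$ have law $\nu_{\beta,u}$, and let $\omega$ be given by \eqref{omega} with $\zeta=u+\nabla\psi$. For every $\ep>0$, w.o.p.,
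\[
\max_x|\psi(x)|\leq L^\ep\qquad\text{and}\qquad\fint_{\Lambda_\rho}\omega^{d+2}\leq C_0\quad\text{for all }\rho\in[L^\ep,L/10].
\]
\end{proposition}

\begin{proof}
Equip the functions of zero mean with the Euclidean norm $\|\nabla\psi\|$. By \eqref{hess} and Proposition~\ref{ellip}(ii), the inequality \eqref{conc} applies to $\nu_{\beta,u}$ with $\lambda=a_*$. The variable $\psi(x)$ is centered. Its squared Lipschitz constant is the diagonal value of the Green function of the torus, which is at most $C\log L$. This gives the first bound.

For the second, let $\bar\Psi:=\fint_{\Lambda_{3\rho}}\Psi_x$ and $Y(\psi):=\langle\bar\Psi\rangle$. By Proposition~\ref{tails} and the observation following \eqref{same}, $\E Y\leq C$. The function $\bar\Psi$ is $L^{o(1)}\rho^{-d/2}$-Lipschitz in $\eta$. By \eqref{tilt} and \eqref{HS}, the derivative of $Y$ in the direction $g$ satisfies
\[
|\cov(\bar\Psi,g\cdot z)|\leq L^{o(1)}\rho^{-d/2}\,\mathbf E\|\nabla(pg)\|.
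\]
We have $\|\nabla(pg)\|\leq\|\nabla g\|+C\|pg-g\|$. By Jensen's inequality and Proposition~\ref{ellip}(i),
\[
\mathbf E\|pg-g\|^2\leq\sum_{x,y}\a(x,y)(g(x)-g(y))^2\leq(\log L)^C\|\nabla g\|^2.
\]
So $Y$ is $L^{o(1)}\rho^{-d/2}$-Lipschitz, and \eqref{conc} shows that $Y\leq\E Y+1$ w.o.p. We conclude by Proposition~\ref{ellip}(iii) and a union bound over $\rho$.
\end{proof}

\section{A H\"older estimate under averaged ellipticity}\label{s5}

This section is deterministic, and its constants depend only on $d$ and $K$. Let $\a_t(x,y)\geq0$ be symmetric, continuous in $t$, and equal to zero when $|x-y|>\ell$. Define $\omega$ from $\a_t$ by \eqref{omega}.

\begin{proposition}\label{holder}
For every $K\geq1$ there is $\alpha=\alpha(d,K)\in(0,1]$ such that the following holds. Let $10\ell\leq\rho_0\leq\rho_1\leq L/10$, and assume that $\fint_{Q_\rho}\omega^{d+2}\leq K$ for all $\rho\in[\rho_0,\rho_1]$. If
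\[
\partial_tw(x)=\sum_y\a_t(x,y)(w(y)-w(x))\qquad\text{on }(-\rho_1^2,0]\times\T_L,
\]
then $\osc_{Q_{\rho_0}}w\leq C(\rho_0/\rho_1)^\alpha\sup|w|$.
\end{proposition}

\begin{proof}
It suffices to prove that $\osc_{Q_{\rho/4}}w\leq(1-c)\osc_{Q_\rho}w$ for $\rho\in[\rho_0,\rho_1]$. Normalize $w$ so that $0\leq w\leq1$ on $Q_\rho$. Replacing $w$ by $1-w$ if necessary, we may assume that $w\geq1/2$ on at least half of
\[
Q^-:=(-\rho^2/2,-\rho^2/4]\times\Lambda_{\rho/2}.
\]
All the cutoff functions below take values in $[0,1]$ and are supported in $\Lambda_{9\rho/10}$. Since $\ell\leq\rho/10$, only the values of $w$ in $Q_\rho$ will appear. For a small $\delta>0$, set
\[
g:=\log\frac{1+\delta}{w+\delta},\qquad N:=\log(1+1/\delta),\qquad\text{so that }0\leq g\leq N.
\]

\emph{Step 1: the mean of $g$ is $O(\sqrt N)$.} For $A,B>0$ and $a,b\geq0$,
\[
(B-A)\Big(\frac{b^2}B-\frac{a^2}A\Big)=(a-b)^2-\Big(a\sqrt{B/A}-b\sqrt{A/B}\Big)^2 .
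\]
When $a=b=1$, the last square is at least $(\log B/A)^2$. Apply this with $A,B$ the values of $w+\delta$ at $x,y$, and $a,b$ the values of a $C/\rho$-Lipschitz cutoff $\chi$. We obtain
\begin{equation}\label{logest}
\frac d{dt}\sum_x\chi^2g+\frac12\sum_{x,y:\,\chi(x)=\chi(y)=1}\a_t(x,y)(g(x)-g(y))^2\leq\frac C{\rho^2}\sum_{\Lambda_\rho}\omega.
\end{equation}
First take $\chi=1$ on $\Lambda_{3\rho/4}$ and integrate in time. The integral of the second term is at most $CN\rho^d$. By the Cauchy--Schwarz inequality and the bound on $\omega$, the integral of $|\nabla g|$ over $(-\rho^2,0]\times\Lambda_{3\rho/4}$ is at most $C\sqrt N\rho^{d+1}$.

Now let $\chi_1$ be a cutoff equal to $1$ on $\Lambda_{\rho/2}$ and supported in $\Lambda_{3\rho/4}$. Let $\bar g(t)$ be the spatial mean of $g$ with weight $\chi_1^2$. The Poincar\'e inequality gives
\[
\int_{-\rho^2}^0\sum_{\Lambda_{3\rho/4}}|g-\bar g(t)|\,dt\leq C\sqrt N\rho^{d+2}.
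\]
Since $g\leq\log2$ on half of $Q^-$, there is a time $t_0\in(-\rho^2/2,-\rho^2/4]$ with $\bar g(t_0)\leq C\sqrt N$. By \eqref{logest} applied with $\chi_1$, we have $\bar g(t)\leq\bar g(t_0)+C$ for $t\geq t_0$. Therefore $\fint_{Q_{\rho/2}}g\leq C\sqrt N$.

\emph{Step 2: De Giorgi's iteration.} Put $q:=d+2$, $k_j:=\frac12-2^{-j-2}$, and $Q^j:=Q_{\rho(1+2^{-j})/4}$. Define
\[
g_j:=(g/N-k_j)_+,\qquad m_j:=\rho^{-d-2}\,|\{g_j>0\}\cap Q^j|.
\]
Step 1 gives $m_0\leq CN^{-1/2}$. Each $g_j$ is a convex function of $w$, so it is a subsolution, and $0\leq g_j\leq1$.

Let $\chi$ be equal to $1$ on $Q^{j+1}$ and to $0$ outside $Q^j$, with Lipschitz constants $C2^j/\rho$ in space and $C2^j/\rho^2$ in time. Put $f:=\chi g_j$. Test the inequality for $g_j$ with $\chi^2g_j$, and use the identity
\[
(B-A)(b^2B-a^2A)=(bB-aA)^2-AB(a-b)^2.
\]
Together with H\"older's inequality, this gives
\[
\sup_t\sum_xf^2+\int\sum_{x\sim y}\a_t(x,y)(f(x)-f(y))^2\,dt\leq\frac{C4^j}{\rho^2}\int_{Q^j}(1+\omega)\indc_{\{g_j>0\}}\leq C4^j\rho^dm_j^{1-1/q}=:\mathcal E.
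\]
Let $s:=2q/(q+1)$, so that $1<s<2\leq d$ and $s/(2-s)=q$. H\"older's inequality yields
\[
\int\sum|\nabla f|^s\,dt\leq C\mathcal E^{s/2}\rho^{(d+2)(1-s/2)}.
\]
The Sobolev inequality on $\Z^d$ implies $\sum|f|^{s(1+2/d)}\leq C(\sum f^2)^{s/d}\sum|\nabla f|^s$. Moreover $f\geq2^{-j-3}$ on $\{g_{j+1}>0\}\cap Q^{j+1}$. Combining these three facts, the powers of $\rho$ cancel and
\[
m_{j+1}\leq C^{j+1}m_j^{\theta},\qquad\theta:=\frac{q-1}{q+1}\cdot\frac{d+2}d=\frac{d^2+3d+2}{d^2+3d}>1.
\]
If $\delta$ is small enough in terms of $d$ and $K$, then $m_j\to0$. Thus $g\leq N/2$ on $Q_{\rho/4}$. This means that $w\geq\sqrt{\delta(1+\delta)}-\delta>0$ on $Q_{\rho/4}$.
\end{proof}

\section{Derivatives of the Langevin dynamic}\label{s6}

Fix an affine map $I\ni s\mapsto(\beta_s,u_s)\in\K$, and let $(b,v)$ be its velocity. All the estimates below are uniform in this map.

\subsection{The stationary dynamic}

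Take independent two-sided Brownian motions indexed by $\T_L$, and let $\bar B_t$ be their projection on the functions of zero mean. Consider the Langevin dynamic
\begin{equation}\label{lang}
d\psi_s=\nabla\cdot J(\beta_s,\zeta_s)\,dt+\sqrt2\,d\bar B_t,\qquad\zeta_s:=u_s+\nabla\psi_s.
\end{equation}
It is reversible with respect to $\nu_{\beta_s,u_s}$. A superscript $(n)$ denotes $\partial_s^n$. The forms $\zeta^{(1)}=v+\nabla\psi^{(1)}$ and $\zeta^{(n)}=\nabla\psi^{(n)}$, $n\geq2$, are closed.

For $\F$ as in Proposition~\ref{der}, the chain rule gives
\begin{equation}\label{chain}
\partial_s^n\big(\F(\beta_s,\zeta_s)\big)=D\F[\zeta^{(n)}]+S_n(\F).
\end{equation}
Here $S_1(\F)=b\,\partial_\beta\F$. For $n\geq2$, $S_n(\F)$ is a linear combination, with bounded coefficients, of the terms
\begin{equation}\label{terms}
\partial_\beta^jD^k\F[\zeta^{(n_1)},\dots,\zeta^{(n_k)}],\qquad n_i\geq1,\quad j+n_1+\dots+n_k=n,\quad j+k\geq2.
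\end{equation}
Differentiating \eqref{lang} and using \eqref{hess}, we get
\begin{equation}\label{lin}
\partial_t\psi^{(n)}(x)=\sum_y\a_t(x,y)\big(\psi^{(n)}(y)-\psi^{(n)}(x)\big)+\nabla\cdot G_n(x).
\end{equation}
In this equation, $\a_t$ is evaluated at $(\beta_s,\zeta_s(t))$, $G_1:=DJ[v]+b\,\partial_\beta J$, and $G_n:=S_n(J)$ for $n\geq2$. By Proposition~\ref{der},
\begin{equation}\label{G1}
\|G_1\|_\infty\leq(\log L)^C.
\end{equation}

\begin{lemma}\label{exist}
There is a family $(\psi_s)_{s\in I}$ of solutions of \eqref{lang} which is smooth in $s$ and jointly stationary in space and time, and such that $\psi_s(t)$ has law $\nu_{\beta_s,u_s}$. Its derivatives solve \eqref{lin}, and for every $n\geq1$ they satisfy the deterministic bound
\begin{equation}\label{crude}
\|\psi^{(n)}\|_\infty\leq L^{C_n}.
\end{equation}
\end{lemma}

\begin{proof}
Solve \eqref{lang} from the initial condition $0$ at time $-T$. The drift is smooth with bounded derivatives, so the solution is smooth in $s$. Its derivatives have zero mean and solve \eqref{lin}. Proposition~\ref{ellip}(ii) and the Poincar\'e inequality give
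\[
\frac d{dt}\|\psi^{(n)}\|\leq-L^{-3}\|\psi^{(n)}\|+C\|G_n\|.
\]
By induction and the first assertion of Proposition~\ref{der}, the bound \eqref{crude} holds uniformly in $T$.

For the same reason, two solutions of \eqref{lang} driven by the same noise approach each other at rate $L^{-3}$. Hence, for each $s$, the solution converges as $T\to\infty$ to the stationary one, in probability and locally uniformly in time. By \eqref{crude} and \eqref{LK}, all the derivatives in $s$ converge as well.
\end{proof}

When the time variable is omitted, it is equal to $0$. For a random form $\theta$ depending on $s$, we write
\[
\|\theta\|_p:=\Big(\int_I\E\fint_{E_L}|\theta|^p\,ds\Big)^{1/p}.
\]
Multiply \eqref{lin} by $\psi^{(n)}$, sum over $x$, and take the expectation. The time derivative vanishes by stationarity, so Proposition~\ref{ellip}(ii) gives the energy estimate
\begin{equation}\label{energy}
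\|\nabla\psi^{(n)}\|_2\leq a_*^{-1}\|G_n\|_2\leq L^{o(1)}\|G_n\|_2.
\end{equation}

\subsection{The self-improving bound}

\begin{definition}
An exponent $\kappa\geq0$ is \emph{admissible} if, for every $\ep>0$, w.o.p.,
\[
\sup_{s\in I}\max_{e}|\zeta_s^{(1)}(e)|\leq L^{\kappa+\ep}.
\]
\end{definition}

By \eqref{crude}, admissible exponents exist. It is clear from the definition that their infimum is admissible. The next three lemmas are the steps (i)--(iii) of the outline.

\begin{lemma}\label{tame}
If $\kappa$ is admissible, then for every $n\geq1$ and both choices of $\F$,
\[
\|\zeta^{(n)}\|_2+\big\|\partial_s^n\big(\F(\beta_s,\zeta_s)\big)\big\|_2\leq L^{n\kappa+o(1)}.
\]
\end{lemma}

\begin{proof}
The case $n=1$ follows from \eqref{G1}, \eqref{energy} and Proposition~\ref{der}. Let $n\geq2$ and assume the result for $n-1$. Fix $\ep>0$, put $M:=L^{\kappa+\ep}$, and let $\mathcal G$ be the event that $|\zeta^{(1)}_s(e)|\leq M$ for all $s$ and $e$. By \eqref{crude} and Proposition~\ref{der}, the contribution of $\mathcal G^c$ to $\|S_n(\F)\|_2$ is negligible.

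Let $m:=n-2$ and $1\leq i\leq m$. On $\mathcal G$, apply \eqref{GN} to the function $s\mapsto\zeta_s^{(1)}(e)$. Raise the result to the power $2m/i$, and average over $e$ and the randomness. Since $\|\zeta^{(n-1)}\|_2\leq M^{n-1}$ for large $L$, we obtain
\[
\|\zeta^{(i+1)}\indc_{\mathcal G}\|_{2m/i}\leq CM^{1-i/m}\big(\|\zeta^{(n-1)}\|_2+M\big)^{i/m}\leq CM^{i+1}.
\]
For $i=0$, the same bound holds in the supremum norm, by the definition of $\mathcal G$.

In each term \eqref{terms} we have $\sum_l(n_l-1)=n-j-k\leq m$. So the reciprocals of the exponents $2m/(n_l-1)$ add up to at most $1/2$. (If $n=2$, all the $n_l$ equal $1$ and only the supremum norm is used.) Proposition~\ref{der} and H\"older's inequality now give
\[
\|S_n(\F)\|_2\leq(\log L)^CM^n.
\]
Taking $\F=J$ in this bound and using \eqref{energy}, we get $\|\zeta^{(n)}\|_2\leq L^{o(1)}M^n$. The same bound for $\partial_s^n\F$ follows from \eqref{chain} and Proposition~\ref{der}. Since $\ep$ is arbitrary, the induction is complete.
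\end{proof}

\begin{lemma}\label{height}
If $\kappa$ is admissible, then for every $\ep>0$, w.o.p., $\sup_s\max_x|\psi_s^{(1)}(x)|\leq L^{\kappa+\ep}$.
\end{lemma}

\begin{proof}
By \eqref{crude}, $\psi_s(x)$ is $L^C$-Lipschitz in $s$. Proposition~\ref{fluct} and a union bound over a fine grid of values of $s$ show that, w.o.p., $\sup_s\max_x|\psi_s(x)|\leq L^{\ep/2}$.

Fix $K$ and $n\geq2$. Since $\psi^{(n)}$ has zero mean, $|\psi^{(n)}(x)|\leq\sum_e|\zeta^{(n)}(e)|$. By Lemma~\ref{tame} and Markov's inequality, with probability at least $1-L^{-K}$,
\[
\max_x\|\psi^{(n)}(x)\|_{L^2(I)}\leq L^{n\kappa+d+K+1}.
\]
When both events occur, \eqref{LK} with $j=1$ and $m=n-1$ gives
\[
\sup_s\max_x|\psi_s^{(1)}(x)|\leq CL^{\ep/2}L^{(n\kappa+d+K+1)/(n-1)}.
\]
If $n$ is large enough in terms of $\kappa$, $K$ and $\ep$, the right side is at most $L^{\kappa+\ep}$ for large $L$. Since $K$ is arbitrary, the lemma follows.
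\end{proof}

\begin{lemma}\label{zero}
The exponent $0$ is admissible.
\end{lemma}

\begin{proof}
Let $\kappa$ be the smallest admissible exponent, and suppose that $\kappa>0$. Set $\tau:=\min(\kappa/4,1/2)$ and fix $\ep\in(0,\tau)$. Let $\rho_0:=L^\ep$ and $\rho_1:=L^\tau$, and fix $s\in I$.

By Proposition~\ref{fluct} and stationarity, the set of times $t\in(-\rho_1^2,0]$ at which the bound on $\omega$ in that proposition fails has negligible expected length. Moreover $\omega\leq L^{o(1)}$ at all times, by Proposition~\ref{ellip}. Hence, w.o.p.,
\[
\fint_{Q_\rho}\omega^{d+2}\leq C_0+1\qquad\text{for all }\rho\in[\rho_0,\rho_1].
\]
Let $\alpha:=\alpha(d,C_0+1)$ be the exponent of Proposition~\ref{holder}. It does not depend on $\ep$.

Let $\widetilde\a_t(x,y):=\a_t(x,y)\indc_{\{|x-y|\leq\ell\}}$. This truncation does not increase $\omega$. By Proposition~\ref{ellip}(i), \eqref{G1} and \eqref{crude}, the function $\psi^{(1)}$ solves the parabolic equation with coefficients $\widetilde\a_t$ and a source term bounded by $(\log L)^C$. Let $w$ solve the same equation without source, with the same values at time $-\rho_1^2$. The maximum principle, Lemma~\ref{height} and stationarity give, w.o.p.,
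\[
|w|\leq L^{\kappa+\ep}\qquad\text{and}\qquad|w-\psi^{(1)}|\leq\rho_1^2(\log L)^C\qquad\text{on }(-\rho_1^2,0]\times\T_L.
\]
Apply Proposition~\ref{holder} to $w$. For every edge $e$ at the origin, we obtain, w.o.p.,
\[
|\nabla\psi^{(1)}_s(e)|\leq CL^{\alpha(\ep-\tau)}L^{\kappa+\ep}+L^{2\tau+\ep}\leq CL^{\kappa-\alpha\tau+2\ep},
\]
where we used $2\tau\leq\kappa-\alpha\tau$. By stationarity, this holds for every edge. Since $\nabla\psi_s^{(1)}$ is $L^C$-Lipschitz in $s$, a union bound over a fine grid extends it to all $s\in I$ at once. As $\ep$ is arbitrary, $\kappa-\alpha\tau$ is admissible. This contradicts the minimality of $\kappa$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

\begin{proof}[Proof of Theorem~\ref{main}]
The limit exists by Proposition~\ref{rate}. It is continuous, being a locally uniform limit of continuous functions. Put $f_L(s):=\sigma_L(\beta_s,u_s)$. Since $\psi_s$ has law $\nu_{\beta_s,u_s}$, the identity \eqref{same} gives
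\[
f_L'(s)=L^{-d}\,\E\sum_e\Big(v(e)\,\langle U'(\eta(e))\rangle+b\,\langle V_1(\eta(e))\rangle\Big),
\]
where $\langle\cdot\rangle$ is evaluated at $(\beta_s,\zeta_s)$. The two brackets are the two choices of $\F$. By \eqref{crude} and Proposition~\ref{der}, we may differentiate under the expectation. Lemmas~\ref{tame} and \ref{zero} then yield, for every $m\geq1$,
\[
\|f_L^{(m+1)}\|_{L^2(I)}\leq L^{o(1)}.
\]
For large $k$, let $g_k:=f_{2^{k+1}}-f_{2^k}$. Then $\|g_k^{(m+1)}\|_{L^2(I)}\leq C_m2^k$, and Proposition~\ref{rate} gives $\|g_k\|_\infty\leq C2^{-k/2}$. For any $j\geq1$, the inequality \eqref{LK} with $m=6j$ gives
\[
\|g_k^{(j)}\|_\infty\leq C_j\,2^{-5k/12}\,2^{k/6}=C_j\,2^{-k/4}.
\]
The series $\sum_kg_k$ therefore converges in $C^j(I)$ for every $j$. So $s\mapsto\sigma(\beta_s,u_s)$ is smooth, and its derivatives are bounded uniformly over all segments in $\K$.

Apply this to the segments which cross $\K$ parallel to a coordinate axis. All the pure derivatives $\partial_\beta^j\sigma$ and $\partial_{u_i}^j\sigma$ are then bounded in the interior of $\K$. For any smooth $\chi$ compactly supported in this interior, the pure derivatives of $\chi\sigma$ of every order belong to $L^2$. Since $|\xi|^{2j}\leq C_j\sum_i\xi_i^{2j}$, Plancherel's theorem shows that $\chi\sigma$ belongs to every Sobolev space $H^j$. Hence $\sigma$ is smooth in the interior of $\K$, and $\K$ was arbitrary.
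\end{proof}

\end{document}
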